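\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\zz{\mathbf{Z}}
\def\rr{\mathbf{R}}
\def\cc{\mathbf{C}}
\def\hh{\mathbf{H}}
\def\ff{\mathbf{F}_2}
\def\ab{\mathrm{ab}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Zero surgery and topological homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed 3--manifolds with the homology of $S^1\times S^2$ that are not topologically homology cobordant to surgery on any knot in $S^3$. In fact, no manifold in their homology cobordism classes has a fundamental group normally generated by one element. The proof places a hypothetical cobordism between two Seifert fibered caps and counts abelian $SU(2)$ representations modulo 2.
\end{abstract}

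\keywords{Homology cobordism, Dehn surgery, weight, representation variety}

\maketitle

Hedden, Kim, Mark and Park~\cite{hkmp} used Heegaard Floer correction terms to find 3--manifolds with the homology of $S^1\times S^2$ that are not smoothly homology cobordant to zero surgery on a knot in $S^3$. Such invariants leave open the same question for topological cobordisms, where the evidence has pointed the other way. By Freedman's work~\cite{fq}, every homology sphere is topologically homology cobordant to $S^3$, and every homology $S^1\times S^2$ with Alexander polynomial one is topologically homology cobordant to $S^1\times S^2$. Davis~\cite{da} showed that every knot in a homology sphere agrees with a knot in $S^3$ modulo any given term of the solvable filtration. Here we show that topological examples exist nonetheless.

All 3--manifolds and cobordisms are oriented. A \emph{homology cobordism} from $M$ to $M'$ is a compact topological 4--manifold $W$ with $\partial W=M\sqcup -M'$ and $H_*(W,M;\zz)=H_*(W,M';\zz)=0$. A group has \emph{weight one} if it is the normal closure of one element.

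\begin{theorem}\label{main}
There are closed 3--manifolds $M_k$, $k\ge 0$, with the integral homology of $S^1\times S^2$, no two of them homology cobordant, with the following property. If $M'$ is homology cobordant to some $M_k$, then $\pi_1(M')$ does not have weight one.
\end{theorem}

The examples of~\cite{hkmp} themselves have weight one, and to our knowledge Theorem~\ref{main} is new for smooth cobordisms as well.

\begin{corollary}\label{surgery}
Infinitely many homology cobordism classes of homology $S^1\times S^2$'s contain no surgery on a knot in $S^3$. Each of them contains a hyperbolic manifold.
\end{corollary}

\begin{proof}
The group of any surgery on a knot in $S^3$ is normally generated by a meridian. By Myers~\cite{my}, every closed 3--manifold is homology cobordant to a hyperbolic one.
\end{proof}

This implies the topological counterpart of a theorem of Levine~\cite{le}. Each $M_k$ is zero surgery on a knot in a homology sphere, and zero surgery along a locally flat concordance in a homology cobordism yields a homology cobordism. Hence that knot is not concordant in this sense to a knot in $S^3$.

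The proof combines several known ideas. Howie~\cite{ho} showed, by a degree argument for circle--equivariant maps to $SU(2)$, that a free product of three cyclic groups never has weight one. We need his conclusion for groups about which only homological information is available. To produce the necessary representations we follow Fintushel and Stern~\cite{fs} in capping a Seifert fibered space with a mapping cylinder and counting reducibles. Their instanton moduli space is replaced by a real algebraic variety, which requires no smooth structure. Finally, the satellite construction of Cochran, Orr and Teichner~\cite{cot2} forces these representations to be nonabelian at the far end of the cobordism.

To \emph{infect} a 3--manifold $N$ along a curve $\eta$ by a knot $J$, replace a tubular neighborhood of $\eta$ with the exterior of $J$, matching the longitude of $J$ to the meridian of $\eta$. The result $M$ has a degree one map $q\colon M\to N$, which is an integral homology equivalence. A group is \emph{PTFA} if it has a finite normal series with torsion--free abelian quotients. We use the following known properties of the von Neumann invariant $\rho(M,\phi)\in\rr$, where $M$ is a closed 3--manifold, $\phi\colon\pi_1(M)\to\Gamma$, and $\Gamma$ is PTFA.

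\begin{theorem}\label{rho}\leavevmode
\begin{enumerate}
\item For each $M$ there is a constant $C$ with $|\rho(M,\phi)|\le C$ for all $\phi$.
\item Composing $\phi$ with an injection does not change $\rho$.
\item If $\phi$ extends over a homology cobordism from $M$ to $M'$, then $\rho(M,\phi)=\rho(M',\phi)$.
\item Let $M$ be the infection of $N$ along $\eta$ by $J$, and let $\phi\colon\pi_1(N)\to\Gamma$. Then $\rho(M,\phi q_*)-\rho(N,\phi)$ is zero if $\phi(\eta)=1$, and otherwise equals the average of the Levine--Tristram signature function of $J$.
\end{enumerate}
\end{theorem}

Part (1) is due to Cheeger and Gromov~\cite{cg}. For (2) and (3) see~\cite[Proposition 2.10, Lemma 5.9, Proposition 5.13]{cot1}. Part (4) is~\cite[Proposition 3.2]{cot2} when $N$ is a zero surgery. For general $N$, glue $N\times I$ to $S^3_0(J)\times I$ along a neighborhood of $\eta$ and the surgery solid torus. The boundary of this cobordism carries its second homology, both twisted and untwisted, so both of its signatures vanish.

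\section{Seifert Fibered Caps}

Let $E$ be the exterior of a regular fiber in the Brieskorn sphere $\Sigma(3,5,7)$, and let $N=\partial(E\times I)$. Since $E$ is a homology solid torus, $N$ has the homology of $S^1\times S^2$ and $H_1(N)\to H_1(E\times I)$ is an isomorphism. Fix a generator $t\in H_1(N)$.

The manifold $N$ is Seifert fibered over $S^2$ with six exceptional fibers. The quotient of $\pi_1(N)$ by the regular fiber is
$$\Phi=\langle x_1,\dots,x_6\mid x_1^3,\ x_2^3,\ x_3^5,\ x_4^5,\ x_5^7,\ x_6^7,\ x_1\cdots x_6\rangle ,$$
and $H_1(\Phi)=\zz/3\oplus\zz/5\oplus\zz/7$. Choose powers $g_1,g_2,g_3$ of $x_1,x_3,x_5$ such that $g_1g_2g_3$ represents the image of $t$ in $H_1(\Phi)$. They generate the three summands.

Choose disjoint simple closed curves $\eta,\kappa\subset N$, where $\eta$ represents the commutator of lifts of $g_1$ and $g_2$, and $\kappa$ represents $t$. Let $J_k$ be the connected sum of $k$ trefoils, with the handedness for which its average signature is $4k/3$. Let $C$ be the constant of Theorem~\ref{rho} for $N$, and fix $l$ with $4l/3>2C$. \emph{Define $M_k$ by infecting $N$ along $\eta$ by $J_l$ and along $\kappa$ by $J_k$.} Writing $\ab$ for abelianization, we have
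\begin{equation}\label{abelian}
\rho(M_k,\ab)=\rho(N,\ab)+4k/3 ,
\end{equation}
so no two of these manifolds are homology cobordant.

From now on $M=M_k$, the map $q\colon M\to N$ is the degree one map, and $W$ is a homology cobordism from $M$ to $M'$.

The mapping cylinder of the Seifert fibration $N\to S^2$ is a 4--manifold apart from six points, whose neighborhoods are cones on lens spaces. Deleting these open cones leaves a compact 4--manifold $Q$ with $\pi_1(Q)=\Phi$ and $\chi(Q)=-4$. Its boundary is $N\sqcup L$, where $L$ consists of six lens spaces whose groups are generated by the $x_i$.

The double $W\cup_{M'}-W$ has two boundary components, both copies of $M$. Using a mapping cylinder of $q$ at each end, attach the end of $W$ to $Q$ and the end of $-W$ to $E\times I$. Call the result $P_0$. Form $P$ by attaching a 4--cell to each component of $L$ along its universal covering map. The space $P$ is a compact ANR, so by~\cite{we} it has the homotopy type of a finite simplicial complex.

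\begin{lemma}\label{duality}
The map $H_1(\Phi)\to H_1(P)$ is an isomorphism, and $H^2(P;\rr)=0$. There is a class $[P]\in H_4(P;\rr)$ such that, for every injective character $\zeta\colon H_1(P)\to U(1)$, the Hermitian form $\langle z\cup\bar w,[P]\rangle$ on $H^2(P;\cc_\zeta)$ is nondegenerate. If $h^i=\dim_\cc H^i(P;\cc_\zeta)$, then $h^2=2h^1-4$.
\end{lemma}

\begin{proof}
The part of $P_0$ outside $Q$ is a homology circle whose first homology is $H_1(N)$. This gives the first statement.

The map $q$ is a homology equivalence with $\cc_\zeta$ coefficients. Indeed, $\zeta$ is trivial on $\eta$. Its value on $\kappa$ has order 105 and so is not a root of the Alexander polynomial of $J_k$; thus the exterior of $J_k$ and the solid torus it replaces are both acyclic. It follows that each of $Q$ and $E\times I$, extended by the mapping cylinder, satisfies Poincar\'e--Lefschetz duality with $M$ in place of $N$, for coefficients in $\rr$ or $\cc_\zeta$. By the Mayer--Vietoris sequence and the five lemma, so does the pair $(P_0,L)$. Also $\chi(P_0)=\chi(Q)=-4$.

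With real coefficients, $b_1(P_0)=0$ and $b_3(P_0)=b_1(P_0,L)=5$, so $b_2(P_0)=0$. The character $\zeta$ is nontrivial on each lens space, so $H^*(L;\cc_\zeta)=0$. Hence the cup product form on $H^2(P_0;\cc_\zeta)=H^2(P_0,L;\cc_\zeta)$ is nondegenerate, and the twisted Betti numbers of $P_0$ are $0,h^1,h^2,h^1,0$. Thus $h^2-2h^1=-4$.

The 4--cells do not change cohomology in degrees at most 2. Adding rational multiples of them to the fundamental cycle of $(P_0,L)$ gives $[P]$, and the form it defines is the one just considered.
\end{proof}

\section{Deformations of an Abelian Representation}

View $SU(2)$ as the unit sphere in the quaternions $\hh=\cc\oplus\cc j$. The circle $T=U(1)/\{\pm1\}$ acts on $\hh$ by conjugation, fixing $\cc$ and rotating $\cc j$ with weight one. Let $\pi=\pi_1(P)$ and $R=\Hom(\pi,SU(2))$. The fixed points of $T$ in $R$ are the finitely many representations into $U(1)$, and the action is free elsewhere. Set
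$$(a_1,a_2,a_3)=(1/3,\ 1/5,\ 2/7),$$
and let $\alpha_0$ be the fixed point with $\alpha_0(g_\nu)=e^{2\pi i a_\nu}$ for $\nu=1,2,3$. Its adjoint representation is $\rr\oplus\cc_\zeta$, where $\zeta=\alpha_0^2$ is injective on $H_1(P)$.

In this section we replace $P$ by a finite simplicial complex, order its vertices, and choose a maximal tree. Let $n$ be the number of edges outside the tree. A point $y\in SU(2)^n$ labels each oriented edge $ab$ by a unit quaternion $y_{ab}=y_{ba}^{-1}$, equal to 1 on the tree. We also put $y_{aa}=1$. Then $R\subset SU(2)^n$ is the algebraic set on which $y_{ab}y_{bc}y_{ca}=1$ for all triangles.

These equations are too numerous to guarantee any solutions near $\alpha_0$. The next lemma allows us to discard some of them. It is a formal version of the Chern--Weil argument that an anti--self--dual connection on a flat bundle is flat; compare the deformation theory of~\cite{gm}.

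\begin{lemma}\label{isotropic}
Let $y(s)$ be an analytic path in $SU(2)^n$ with $y(0)=\alpha_0$. Suppose that, for some $m\ge1$ and all triangles,
$$y_{ab}y_{bc}y_{ca}=1+s^m o_{abc}+O(s^{m+1}).$$
Then $o$ is a 2--cocycle with coefficients in $\rr\oplus\cc_\zeta$, and $\re(o\cup o)=0$ in $H^4(P;\rr)$.
\end{lemma}

\begin{proof}
Embed $P$ in a Euclidean space and let $U$ be an open set that retracts to it. The preimages $U_a$ of the open stars of vertices cover $U$, with nerve $P$. Let $\{\psi_a\}$ be a subordinate smooth partition of unity. Conjugation by the labels $y^0_{ab}=y_{ab}(0)$ defines a flat bundle of algebras on $U$ with fiber $\hh$, and all forms below take values in it.

We compute modulo $s^{m+1}$. On $U_a$ put $r_a=\sum_c\psi_c\,y^0_{ac}\,y_{ca}$. Then $r_a\equiv1$ modulo $s$, and $r_ay_{ab}\equiv y^0_{ab}r_b$ modulo $s^m$. Hence there are smooth sections $\beta_{ab}$ over $U_a\cap U_b$ with
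\begin{equation}\label{gauge}
r_a\,y_{ab}=(1+s^m\beta_{ab})\,y^0_{ab}\,r_b .
\end{equation}
Multiplying around a triangle shows that $o$ is the \v Cech coboundary of $\beta$, so $o$ is a cocycle. Its values are imaginary because the labels have norm one. Since $o$ is locally constant, $d\beta$ is a \v Cech cocycle, and so $d\beta_{ab}=e_b-e_a$ for some 1--forms $e_a$. The forms $de_a$ patch to a closed 2--form $\gamma$, which represents $\pm o$ under the \v Cech--de Rham correspondence.

The forms $A_a=-dr_a\,r_a^{-1}$ vanish modulo $s$ and satisfy $dA_a+A_a\wedge A_a=0$. Differentiating~\eqref{gauge} gives $A_b-A_a=s^md\beta_{ab}$. Thus the forms $A_a-s^me_a$ patch to a global 1--form $A$, which we now regard as a polynomial in $s$ of degree at most $m$. Its curvature is
$$\Omega=dA+A\wedge A=-s^m\gamma+O(s^{m+1}).$$
We have $\re(\Omega\wedge\Omega)=d\re(A\wedge dA+\frac23A\wedge A\wedge A)$ identically in $s$. The coefficient of $s^{2m}$ shows that $\re(\gamma\wedge\gamma)$ is exact.
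\end{proof}

\begin{lemma}\label{equations}
There is a $T$--equivariant polynomial map
$$f=(f',f'')\colon SU(2)^n\to\rr^n\oplus\cc^{n-3}$$
whose zero set agrees with $R$ near $\alpha_0$. Here $T$ acts trivially on $\rr^n$ and with weight one on $\cc^{n-3}$. The derivative of $f'$ at $\alpha_0$ is onto, with kernel $(\cc j)^n$.
\end{lemma}

\begin{proof}
Let $C^2$ and $Z^2$ be the spaces of 2--cochains and 2--cocycles with coefficients in $\rr\oplus\cc_\zeta$. The imaginary parts of the products $y_{ab}y_{bc}y_{ca}$ define an equivariant polynomial map $F\colon SU(2)^n\to C^2$, whose derivative at $\alpha_0$ is the coboundary.

By Lemma~\ref{duality} there is a complex subspace $D\subset Z^2(P;\cc_\zeta)$ of dimension $h^1-2$ on which the Hermitian form is definite. Extend the quotient map $Z^2\to Z^2/D$ to an equivariant linear map $p$ on $C^2$, and set $f=p\circ F$.

Since $H^1(P;\rr)=H^2(P;\rr)=0$, the coboundary is an isomorphism $\rr^n\to Z^2(P;\rr)$. This gives the statement about $f'$. The twisted coboundary on $\cc^n$ has a kernel of dimension $h^1+1$. Hence the complex summand of $Z^2/D$ has dimension
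$$(n-h^1-1)+h^2-(h^1-2)=n-3 .$$

Clearly $R\subset f^{-1}(0)$. If these sets differ in every neighborhood of $\alpha_0$, the curve selection lemma~\cite[Lemma 3.1]{mi} provides an analytic path in $f^{-1}(0)$ that starts at $\alpha_0$ and immediately leaves $R$. Let $o\ne0$ be its leading term, as in Lemma~\ref{isotropic}. Then $o\in Z^2$ and $p(o)=0$, so $o=zj$ with $z\in D$. Now $\re(o\cup o)=-\re(z\cup\bar z)$ is nonzero on $[P]$ by definiteness, a contradiction.
\end{proof}

Equivariant cohomology will have coefficients in $\ff$, with $H_T^*(\mathrm{point})=\ff[u]$ and $\deg u=2$. A class $x$ of degree $2d$ restricts at a fixed point $\alpha$ to $x(\alpha)u^d$, where $x(\alpha)\in\ff$.

By a \emph{family} we mean the real locus $Z$, assumed compact and nonempty, of a nonsingular irreducible $T$--variety over $\rr$, together with an equivariant regular map $Z\to R$. Every nonempty open subset of $Z$ is Zariski dense. So a regular function that vanishes on such a subset vanishes identically, and one that takes finitely many values is constant, even if $Z$ is disconnected.

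\begin{theorem}\label{family}
There is a family whose image $Y\subset R$ contains $\alpha_0$, and a function $w\colon Y^T\to\ff$ with $w(\alpha_0)=1$, such that
\begin{equation}\label{sum}
\sum_{\alpha\in Y^T}w(\alpha)\,x(\alpha)=0\qquad\text{for all }x\in H^4_T(Y).
\end{equation}
\end{theorem}

\begin{proof}
Let $X$ be the irreducible component of $\{f'=0\}$ through $\alpha_0$. It is $T$--invariant and nonsingular at $\alpha_0$, with tangent space $(\cc j)^n$. The equivariant Thom class of this point gives a class $\delta$ of degree $2n$ on the real locus of $X$. It vanishes on the complement of $\alpha_0$, and $\delta(\alpha_0)=1$.

Suppose first that $f''$ is not identically zero on $X$. We apply resolution of singularities and principalization of ideals, which hold equivariantly over any field of characteristic zero~\cite[Chapter 3]{ko}. They give a nonsingular $T$--variety $\tilde X$, projective and birational over $X$, on which the real coordinates of $f''$ generate the ideal of a divisor $\sum n_iD_i$. Each $D_i$ is nonsingular, irreducible and invariant. Thus $f''$ is the canonical section of the line bundle $\Lambda$ of this divisor, followed by an embedding of $\Lambda$ as a subbundle of the trivial bundle $V$ with fiber $\cc^{n-3}$.

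Now pass to real loci. Those of $\tilde X$ and the $D_i$ are closed smooth $T$--manifolds. The map $\tilde X\to X$ has degree one modulo 2 over a neighborhood of $\alpha_0$, so $\int_{\tilde X}\delta=1$. Let $\omega$ be the equivariant mod 2 Euler class of $V/\Lambda$, which has degree $2n-7$. The Euler class of $V$ is $u^{n-3}$, and that of $\Lambda$ is dual to $\sum n_iD_i$. Therefore
$$u^{n-3}=\int_{\tilde X}\delta\,u^{n-3}=\sum_i n_i\int_{D_i}\delta\,\omega .$$
Let $Z$ be one of the $D_i$ for which the integral is nonzero. If instead $f''$ vanishes identically on $X$, let $Z$ be an equivariant resolution of $X$, and let $\omega=u^{n-3}$.

In both cases $Z$ maps into $f^{-1}(0)$, the $\ff[u]$--linear map $I(x)=\int_Z x\,\omega$ lowers degree by 6, and $I(\delta)=u^{n-3}$. In particular some point of $Z$ maps to $\alpha_0$. By Lemma~\ref{equations} a neighborhood of that point maps into $R$. Hence all of $Z$ does, and $Z$ is a family.

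Its image $Y$ is compact and semialgebraic, and $T$ acts freely on $Y-Y^T$. So $H_T^*(Y,Y^T)=H^*(Y/T,Y^T)$ vanishes in high degrees. Fix a large $d$. Then $H^{2d}_T(Y)$ has a basis $\{v_\alpha\}$, indexed by $Y^T$, with $v_\alpha$ equal to 1 at $\alpha$ and 0 at the other fixed points. Define $w$ by $I(v_\alpha)=w(\alpha)u^{d-3}$. Since $v_{\alpha_0}=u^{d-n}\delta$, we have $w(\alpha_0)=1$. If $x$ has degree 4 then $I(x)=0$, and applying $I$ to $u^{d-2}x=\sum x(\alpha)v_\alpha$ gives~\eqref{sum}.
\end{proof}

\section{Normal Generators}

Fix $Z$, $Y$ and $w$ as in Theorem~\ref{family}. Each $g_\nu$ has finite order, so $\re\alpha(g_\nu)$ is constant on the family. Thus $\alpha(g_\nu)$ lies in the conjugacy class $S_\nu\cong S^2$ of $e^{2\pi ia_\nu}$ for all $\alpha\in Y$. A fixed point of $Y$ is determined by the three signs in $\alpha(g_\nu)=e^{\pm2\pi ia_\nu}$, so we may regard $Y^T$ as a set of vertices of the cube $\{+,-\}^3$.

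\begin{lemma}\label{cube}
All eight vertices lie in $Y^T$, and $w=1$ at each. Moreover, $\alpha([g_1,g_2])\neq1$ for some $\alpha\in Y$.
\end{lemma}

\begin{proof}
Extend $w$ by zero to the whole cube. Each pole of $S_\nu$ has an equivariant Poincar\'e dual of degree 2, with value 1 at that pole and 0 at the other. Pull these classes back to $Y$. The products of two of them with different indices $\nu$ give the indicator functions of the edges of the cube. By~\eqref{sum}, $w$ takes the same value at both ends of every edge. Hence $w$ is identically 1.

If $\alpha(g_1)$ and $\alpha(g_2)$ always commuted, then $\re\alpha(g_1g_2)$ would take only the values $\cos2\pi(a_1\pm a_2)$, and so would be constant. But these two values are distinct, and both occur at fixed points.
\end{proof}

\begin{lemma}\label{nontrivial}
No representation in $Y$ is trivial on $\pi_1(M')$.
\end{lemma}

\begin{proof}
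Since $H_1(M')=\zz$, the Zariski tangent space of $\Hom(\pi_1(M'),SU(2))$ at the trivial representation has dimension 3. The abelian representations already form a 3--manifold. Hence every representation near the trivial one is abelian. If the lemma fails, then an open subset of $Z$, and therefore all of $Z$, gives representations that are abelian on $\pi_1(M')$. Suppose that this is so.

Let $\mathcal O$ be the ring of germs of real analytic functions at a point of $Z$ over $\alpha_0$, with maximal ideal $\mathfrak m$. The family gives a homomorphism $\pi\to(\hh\otimes\mathcal O)^\times$. By Lemma~\ref{cube}, the image of $[g_1,g_2]$ is not 1, so it is not 1 modulo $\mathfrak m^r$ for some $r$. Restrict to the copy of $W$ adjacent to $Q$, and combine with abelianization to obtain
$$\phi\colon\pi_1(W)\to\zz\times(\hh\otimes\mathcal O/\mathfrak m^r)^\times .$$
Since $\alpha_0$ is abelian, the commutator subgroup of $\pi_1(W)$ maps to units congruent to 1 modulo $\mathfrak m$. The powers of $\mathfrak m$ filter this group of units by normal subgroups whose successive quotients are real vector spaces. So the image of $\phi$ is PTFA.

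On $\pi_1(M')$, the map $\phi$ is abelianization followed by an injection. By Theorem~\ref{rho} and~\eqref{abelian},
$$\rho(M,\phi)=\rho(M',\phi)=\rho(M',\ab)=\rho(M,\ab)=\rho(N,\ab)+4k/3 .$$
On $\pi_1(M)$, the map $\phi$ factors through $q_*$, and the induced map $\bar\phi$ on $\pi_1(N)$ is nontrivial on both $\eta$ and $\kappa$. Thus
$$\rho(M,\phi)=\rho(N,\bar\phi)+4k/3+4l/3 .$$
Together these give $4l/3\le2C$, contrary to the choice of $l$.
\end{proof}

The last step is a cohomological form of Howie's argument~\cite{ho}.

\begin{lemma}\label{howie}
If $\mu\in\pi$ is homologous to $g_1g_2g_3$, then $\alpha(\mu)=1$ for some $\alpha\in Y$.
\end{lemma}

\begin{proof}
We have $H_T^*(SU(2),U(1))=H^*(D^2,S^1)$. Hence $H^3_T(SU(2))$ has a single nonzero element $\xi$, and it restricts on $U(1)$ to $u$ times the generator of $H^1(U(1))$. The group $H^3_T(SU(2)^2)$ injects into $H^3(SU(2)^2)$, so multiplication pulls $\xi$ back to the sum of its pullbacks from the two factors.

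Let $\hat Y$ be the union of $Y$ and the cone on $Y^T$, with $T$ acting trivially on the cone. Consider the group of pairs $(g,\theta)$, where $g\in\pi$ and $\theta\colon Y^T\to\rr$ satisfies $\alpha(g)=e^{2\pi i\theta(\alpha)}$ for all $\alpha\in Y^T$. Such a pair defines an equivariant map $\hat Y\to SU(2)$. On $Y$ it is evaluation at $g$, and along the arc from the cone point to $\alpha$ it is $e^{2\pi is\theta(\alpha)}$, $0\le s\le1$. Let $\xi(g,\theta)\in H^3_T(\hat Y)$ be the pullback of $\xi$. This is a homomorphism to an abelian group, so $\xi(g,0)=0$ for $g\in[\pi,\pi]$.

The complement of either $1$ or $-1$ in $SU(2)$ is equivariantly contractible, so a map that misses one of these points pulls $\xi$ back to zero. The map for $(g_\nu,\pm a_\nu)$ misses $-1$. Setting
$$\theta=\pm a_1\pm a_2\pm a_3 ,$$
with the signs given by the vertex of the cube, we find that $\xi(\mu,\theta)=\xi(g_1g_2g_3,\theta)=0$.

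Suppose that $\alpha(\mu)\ne1$ throughout $Y$. Then $\theta-\lfloor\theta\rfloor$ takes values in $(0,1)$. Slide the image of the cone point from $1$ to $-1$ along the upper semicircle, interpolating angles linearly on the arcs. After this homotopy the map for $(\mu,\theta-\lfloor\theta\rfloor)$ misses $1$. Hence $\xi(\mu,\theta-\lfloor\theta\rfloor)=0$, and so $\xi(1,\lfloor\theta\rfloor)=0$.

The map for $(1,\lfloor\theta\rfloor)$ is constant on $Y$ and winds $\lfloor\theta(\alpha)\rfloor$ times around $U(1)$ on the arc to $\alpha$. So $\xi(1,\lfloor\theta\rfloor)$ is the Mayer--Vietoris coboundary of $\lfloor\theta\rfloor u\in H^2_T(Y^T)$. The cone contributes only constants to that sequence, and these extend over $Y$. By exactness there is a class $x\in H^2_T(Y)$ with $x(\alpha)\equiv\lfloor\theta(\alpha)\rfloor$ modulo 2 at every fixed point.

Multiply $x$ by the class dual to the pole $e^{2\pi ia_1}\in S_1$, and apply~\eqref{sum} and Lemma~\ref{cube}. We conclude that the sum of the four integers $\lfloor a_1\pm a_2\pm a_3\rfloor$ is even. But the numbers $a_1\pm a_2\pm a_3$ are
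$$86/105,\qquad 44/105,\qquad 26/105,\qquad -16/105,$$
so the sum is $-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The $M_k$ lie in distinct classes by~\eqref{abelian}. Suppose that $\mu$ normally generates $\pi_1(M')$. Then it generates $H_1(M')\cong H_1(M)\cong H_1(N)$, and after inverting it if necessary we may assume that it corresponds to $t$. Its image in $\pi$ is then homologous to $g_1g_2g_3$. By Lemma~\ref{howie} some representation in $Y$ kills $\mu$, and hence all of $\pi_1(M')$. This contradicts Lemma~\ref{nontrivial}.
\end{proof}

The argument shows that at least two normal generators are needed throughout each of these homology cobordism classes. We do not know whether that minimum can be arbitrarily large for manifolds with the homology of $S^1\times S^2$.

\begin{thebibliography}{99}

\bibitem{cg} J. Cheeger, M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$--cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985) 1--34.

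\bibitem{cot1} T. Cochran, K. Orr, P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$--signatures}, Ann. of Math. 157 (2003) 433--519.

\bibitem{cot2} T. Cochran, K. Orr, P. Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004) 105--123.

\bibitem{da} C. W. Davis, \emph{Topological concordance of knots in homology spheres and the solvable filtration}, J. Topol. 13 (2020) 343--355.

\bibitem{fs} R. Fintushel, R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985) 335--364.

\bibitem{fq} M. Freedman, F. Quinn, \emph{Topology of 4--manifolds}, Princeton University Press (1990).

\bibitem{gm} W. Goldman, J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988) 43--96.

\bibitem{hkmp} M. Hedden, M. H. Kim, T. Mark, K. Park, \emph{Irreducible 3--manifolds that cannot be obtained by 0--surgery on a knot}, Trans. Amer. Math. Soc. 372 (2019) 7619--7638.

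\bibitem{ho} J. Howie, \emph{A proof of the Scott--Wiegold conjecture on free products of cyclic groups}, J. Pure Appl. Algebra 173 (2002) 167--176.

\bibitem{ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Studies 166, Princeton University Press (2007).

\bibitem{le} A. S. Levine, \emph{Nonsurjective satellite operators and piecewise--linear concordance}, Forum Math. Sigma 4 (2016) e34.

\bibitem{mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton University Press (1968).

\bibitem{my} R. Myers, \emph{Homology cobordisms, link concordances, and hyperbolic 3--manifolds}, Trans. Amer. Math. Soc. 278 (1983) 271--288.

\bibitem{we} J. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. 106 (1977) 1--18.

\end{thebibliography}

\end{document}
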